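\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\title{Tame semiorthogonal decompositions of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano threefolds, semiorthogonal decompositions, K3 surfaces, moduli of vector bundles}
\subjclass[2020]{Primary: 14F08; Secondary: 14J45, 14J28, 14D20}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Se}{\mathsf S}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
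\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\begin{abstract}
Let $X$ be a Fano threefold of Picard number one with $-K_X$ very ample, not of genus four. We classify the semiorthogonal decompositions of its derived category whose components have Serre functors of entropy zero. Such components include the derived categories of smooth projective varieties and all fractional Calabi--Yau categories. Up to mutations, the only nontrivial decomposition of this kind is the standard one. For genus ten we obtain infinitely many components of moduli spaces of stable bundles isomorphic to the associated curve of genus two.
\end{abstract}
\maketitle

\section{Introduction}
By Mukai's theorem \cite{M2}, a prime Fano threefold $X$ of genus $10$ is the base locus of a pencil of hyperplane sections of the adjoint variety $G_2$. A double cover $C_X$ of this pencil, of genus $2$, parametrizes bundles of rank $3$ on $X$. Kuznetsov \cite[6.4]{K1} proved that these bundles embed the bounded derived category $D(C_X)$ in $D(X)$ as the orthogonal of two exceptional bundles. Kapustka and Ranestad \cite{KR} proved that for general $X$ they form a component of the moduli space of stable bundles. We ask whether this structure is the only one of its kind, for genus $10$ and for the other Fano threefolds of Picard number one.

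Throughout, $X$ is a smooth complex Fano threefold with $\operatorname{Pic}X=\ZZ h$ and with $-K_X=\iota h$ very ample. The \emph{standard decomposition} of $D(X)$ is the following \cite{K2}:
\begin{itemize}
\item a full exceptional collection of four bundles, for $\PP^3$, $Q^3$, $V_5$ and $X_{22}$;
\item $\langle\cK_X,\cO,\cO(h)\rangle$, for index two and degree $2$, $3$ or $4$;
\item $\langle\cK_X,\cO\rangle$, for index one and genus $3$ or $5$;
\item $\langle\cK_X,U,\cO\rangle$ with $U$ the Mukai bundle, for index one and genus $6,\dots,10$.
\end{itemize}

Let $\cA\subset D(X)$ be an admissible subcategory with Serre functor $\Se_\cA$ and classical generator $G$. We call $\cA$ \emph{tame} if $\sum_i\dim\Hom^i(G,\Se_\cA^kG)$ grows subexponentially in $k$. Equivalently, $\Se_\cA$ has entropy zero in the sense of \cite{DHKK}. Derived categories of smooth projective varieties are tame, and so are fractional Calabi--Yau categories.

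In particular the standard components are tame. Indeed, $\cK_X$ is the derived category of a curve or is fractional Calabi--Yau \cite{K2,K4}, except in genus $5$. In genus $5$ it is the derived category of a sheaf of even Clifford algebras on $\PP^2$ \cite{K3}, and the square of its Serre functor is a shifted twist by a line bundle. Our main result is the following Jordan--H\"older theorem.

\begin{thm}\label{main}
Assume that $X$ is not of index one and genus $4$. Every semiorthogonal decomposition of $D(X)$ into at least two nonzero tame components is obtained from the standard one by mutations.
\end{thm}

Thus the Kuznetsov component of a cubic threefold, of a Gushel--Mukai threefold or of a threefold of genus $10$ is singled out by an intrinsic condition, and so is its embedding, up to mutations. Nothing is assumed about the number of components or their numerical invariants, and the objects involved may be arbitrary complexes.

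The closest earlier result is due to Nordskova and Van den Bergh \cite{NV}. Extending work of Polishchuk \cite{Po}, they proved that mutations and shifts act transitively on the full exceptional collections of $\PP^3$, $Q^3$, $V_5$ and $X_{22}$. The other Fano threefolds of Picard number one have no full exceptional collection. For general varieties the Jordan--H\"older property fails \cite{BBS}, and even rational surfaces may contain phantoms \cite{Kr}. It is asked in \cite{E} whether a Fano threefold can contain one. Write $\rk\cA$ for the rank of the numerical Grothendieck group $K(\cA)$. The next result assumes nothing about the orthogonal of $\cA$.

\begin{thm}\label{small}
A nonzero tame admissible subcategory $\cA\subset D(X)$ with $\rk\cA\le1$ is generated by an exceptional object. In particular, the Serre functor of any phantom or quasi-phantom in $D(X)$ has positive entropy.
\end{thm}

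For genus $10$ we deduce the following.

\begin{thm}\label{ten}
Let $X$ be any prime Fano threefold of genus $10$. Let $C$ be a smooth projective curve and $\Theta\colon D(C)\to D(X)$ a fully faithful functor such that the orthogonal of its image is generated by an exceptional collection. Then $C\cong C_X$, and the image of $\Theta$ is a mutation of $\cK_X$. Up to a shift the objects $\Theta(\cO_y)$ are stable vector bundles, and they form a connected component, isomorphic to $C_X$, of the moduli space of stable sheaves. Arbitrarily large ranks occur.
\end{thm}

We have not been able to remove the tameness hypothesis. In particular we do not exclude phantoms of positive entropy, and we do not show that every exceptional object belongs to a mutation of the standard decomposition.

From \cite{NV} we take the idea of restricting to an anticanonical K3 surface $S$ and comparing mutations with the Hurwitz action on its group of autoequivalences, which was determined by Bayer and Bridgeland \cite{BB}. In their setting the autoequivalence attached to a component is known in advance to be a spherical twist. Here the problem is to identify it. A convexity property of the mass shows that, for a tame component, it is a power of a loop around one special point of a modular curve. The Kodaira--Spencer class of $S\subset X$ then controls the direction of this loop.

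In section 2 we introduce the autoequivalences, and in section 3 we prove the convexity. In section 4 we study a single component and prove Theorem \ref{small}. Theorem \ref{main} is proved in section 5, and Theorem \ref{ten} in the last section.

\section{The twists}
All functors are Fourier--Mukai functors; for projections to admissible subcategories see \cite{K5}. We write $\Nat^i(F,F')$ for the morphisms of degree $i$ between their kernels. The thick subcategory generated by an object $W$ is denoted by $\langle W\rangle$.

Let $i\colon S\to X$ be a very general anticanonical surface. By the Noether--Lefschetz theorem $\operatorname{Pic}S=\ZZ h$. Put $h_S^2=2m$, so that $2\le m\le 11$ and $m\neq10$. Each of our proofs involves only countably many admissible subcategories. We choose $S$ so that it does not lie in the support of any of them, unless that support is $X$.

Let $N\cong\ZZ^3$ be the algebraic Mukai lattice of $S$. A \emph{root} is a class $\delta\in N$ with $\delta^2=-2$. Every root has nonzero rank.

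Let $\cA\subset D(X)$ be admissible, let $\pi$ be the right adjoint of the inclusion, and let $\Phi\colon\cA\to D(S)$ be the restriction of $i^*$. Its right adjoint is $\Phi^R=\pi i_*$. The \emph{twist} $T_\cA$ is defined by the triangle
\begin{equation}\label{tw}
\Phi\Phi^R\longrightarrow\id\stackrel{\eta}{\longrightarrow}T_\cA .
\end{equation}
The functor $\Phi$ is spherical with cotwist $\Se_\cA[-3]$. By \cite{Ad}, \cite{HS} and \cite[Theorem A.1]{KP}, the twist is an autoequivalence of $D(S)$, and
\begin{equation}\label{rules}
T_\cA\Phi\cong\Phi\,\Se_\cA[-1],\qquad
T_{\langle\cA,\cB\rangle}\cong T_\cA T_\cB,\qquad
T_{D(X)}\cong\otimes\,\cO_S(-\iota h)[2].
\end{equation}
By the second formula, mutations of adjacent components act on the twists by the Hurwitz move $(x,y)\mapsto(xyx^{-1},x)$ and its inverse. If $\cA$ is generated by an exceptional object $F$, then $T_\cA$ is the spherical twist $T_W$ of $W=i^*F$.

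\begin{lemm}\label{num}
The twist $T_\cA$ acts trivially on $H^{2,0}(S)$. The image of $1-T_\cA$ on $N$ lies in $i^*K(\cA)$. If $\rk\cA\le1$, then $T_\cA$ acts on $N$ as the identity or as the reflection in a root.
\end{lemm}
\begin{proof}
The first two claims follow from \eqref{tw}, since $i_*$ kills $H^{2,0}(S)$. The Euler form of $X$ is unimodular, so if $K(\cA)=\ZZ e$ then $\chi(e,e)=\pm1$. By \eqref{tw}, $T_\cA$ is the reflection in $i^*e$, which has square $-2\chi(e,e)$. This square is negative, because autoequivalences preserve the orientation of positive planes \cite{BB}.
\end{proof}

Let $\pi'$ be the cone of $\pi\to\id$, that is, the projection to $\cA^\perp$. The octahedral axiom for $i^*\pi i_*\to i^*i_*\to\id$ gives a morphism $\eta'\colon T_\cA\to T_{D(X)}$ with cone $i^*\pi'i_*[1]$, such that $\eta'\eta$ is the morphism \eqref{tw} for $D(X)$. For $s\in H^0(\cO_S(\iota h))$ put
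$$
\xi=s\circ\eta'\colon T_\cA\to[2],\qquad
\kappa=\xi\circ\eta\in\Nat^2(\id,\id)=HH^2(S).
$$
The morphism $\eta'\eta$ is the universal linkage class of $S\subset X$. By \cite[\S3]{KM} it is the product of the universal Atiyah class with the class of the conormal sequence. Hence $\kappa\in H^1(T_S)\subset HH^2(S)$ is the Kodaira--Spencer class of the deformation $s$ of $S$.

The Kodaira--Spencer map of the anticanonical system is not zero. Otherwise $H^{2,0}(S)$ would be invariant under monodromy, which acts irreducibly on the vanishing cohomology. We fix $s$ with $\kappa\ne0$. Then $\eta\neq0$ and $\xi\neq0$ for every $\cA$.

\begin{lemm}\label{ks}
Let $W\in D(S)$ be spherical. The morphism $\kappa$ does not factor through any kernel $Q$ in the thick subcategory generated by $D(S)\boxtimes W$.
\end{lemm}
\begin{proof}
Identify $H^1(T_S)$ with $H^{1,1}(S)$. The product into $HH^4(S)\cong\CC$ is then a nonzero multiple of the intersection form \cite{CV}. It is nondegenerate on $h^\perp$, and $\kappa\in h^\perp$. Choose $\kappa'\in h^\perp$ with $\kappa'\kappa\ne0$. The class $\kappa'$ acts naturally on all kernels, so it suffices to show that it acts by zero on $Q$. This action depends only on the image of $\kappa'$ in $HH^2(\langle W\rangle)$.

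The algebra $\RHom(W,W)$ is quasi-isomorphic to $\CC[x]/x^2$ with $\deg x=2$. Its reduced Hochschild cochains with $n$ inputs have degree $-n$ or $2-n$. Hence $HH^2(\langle W\rangle)$ injects into $\Ext^2(W,W)$, which the trace identifies with $H^2(\cO_S)$. The trace of $\kappa'$ on $W$ is its contraction with $c_1(W)\in\ZZ h$, which is zero.
\end{proof}

\section{The modular curve and the mass}
For $\tau$ in the upper half plane $\HH$ let $Z_\tau=(e^{\tau h},-)\colon N\to\CC$. For each $v\in N$ with $v^2<0$ there is a unique $\tau_v\in\HH$ with $Z_{\tau_v}(v)=0$. Let $\HH^\circ$ be the complement of the points $\tau_\delta$, where $\delta$ runs over the roots.

Let $\cH$ be the quotient of Bridgeland's component of the space of stability conditions on $S$ by $\widetilde{GL}{}_2^+(\mathbb R)$. By \cite{Br,BB}, $\cH$ is the universal cover of $\HH^\circ$, and all autoequivalences act on it. The group
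$$\Pi=\operatorname{Aut}D(S)/[1]$$
is the orbifold fundamental group of the quotient of $\HH^\circ$ by the Fricke group of level $m$ \cite{FL,NV}.

The \emph{special points} of this quotient are its cusps, its elliptic points and its \emph{holes}, the images of the $\tau_\delta$. Each has a cyclic \emph{local group} in $\Pi$, defined up to conjugacy. The local group of the cusp $\infty$ is generated by $t=\otimes\,\cO_S(-h)$. The local groups of cusps and elliptic points act faithfully on $\HH$. The local group of a hole contains a spherical twist, and we call the hole \emph{ordinary} if this twist generates it.

For our values of $m$ the quotient has genus zero. Besides $\infty$ it has $e_0$ ordinary holes and at most one more special point $q$. These are given by the classical signatures of the Fricke groups (see \cite[\S4]{FL}); the last row is the order of the local group of $q$.
$$
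\begin{array}{c|ccccccc}
m&2&3&4&5&7&6,\,8,\,9&11\\ \hline
e_0&1&1&1&2&2&2&4\\
q&\text{elliptic}&\text{hole}&\text{cusp}&\text{elliptic}&\text{elliptic}&\text{cusp}&\text{none}\\
\text{order}&4&\infty&\infty&2&3&\infty&
\end{array}
$$
For $m=3$ the spherical twist at $q$ is the cube of a generator. In every case
\begin{equation}\label{free}
\Pi=\langle a_1\rangle*\dots*\langle a_e\rangle,\qquad t=a_1\cdots a_e,
\end{equation}
where the $a_j$ generate local groups of the special points other than $\infty$.

The aim of this section is the following.

\begin{prop}\label{local}
If $\cA$ is tame, then $T_\cA$ lies in a local group.
\end{prop}

The relation between entropy and the action on $\HH$ is studied in \cite[\S6]{FL} and \cite{NT}. We need to work on $\cH$, since the twist of a phantom acts trivially on $\HH$.

Pull back the hyperbolic metric to $\cH$. The completion $\overline\cH$ has extra points of infinite cone angle over the $\tau_\delta$. By a \emph{taut path} we mean a unit speed path in $\overline\cH$ made of geodesic segments, which meet only at extra points and there make angles at least $\pi$.

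Represent $\sigma\in\cH$ by a stability condition with central charge $Z=Z_\tau/(\sqrt{2m}\operatorname{Im}\tau)$. Then $|Z(v)|$ is the length of the orthogonal projection of $v$ to the positive plane of $\tau$. For $v^2<0$ this gives
\begin{equation}\label{sinh}
|Z(v)|=\sqrt{-v^2}\,\sinh d(\tau,\tau_v).
\end{equation}
The \emph{mass} of $E$ is $M_E(\sigma)=\sum|Z(E_j)|$, summed over the Harder--Narasimhan factors of $E$. It is continuous in $\sigma$, and $M_{gE}(g\sigma)=M_E(\sigma)$ for $g\in\Pi$.

\begin{prop}\label{convex}
Let $E$ be spherical. Along any taut path, $M_E$ extends continuously across the extra points and satisfies $M_E''\ge M_E$ in the sense of distributions.
\end{prop}
\begin{proof}
Consider first a point $\sigma\in\cH$, with Harder--Narasimhan factors $E_j$. Near $\sigma$ the phases of the $E_j$ stay in disjoint intervals, so
\begin{equation}\label{supp}
M_E=\sum M_{E_j}\ge\sum|Z(E_j)|,\quad\text{with equality at }\sigma .
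\end{equation}
By Mukai's lemma \cite[\S2]{BB} the $E_j$ are rigid, so $v(E_j)^2<0$. Along a geodesic with arclength $z$, the distance $d$ to a fixed point satisfies $\cosh d=a\cosh(z-z_0)$ with $a\ge1$. So $u=\sinh d$ satisfies $u''=u+(a^2-1)u^{-3}\ge u$. By \eqref{sinh} and \eqref{supp}, $M_E$ is touched from below at every point by a function with $u''\ge u$. This proves the inequality on each segment.

Now let $p$ be an extra point over $\tau_\delta$. We must show that $M_E$ has a limit at $p$, and that its derivatives along two rays from $p$ at an angle at least $\pi$ have nonnegative sum.

\emph{Step 1. Coordinates near $p$.} Let $Z_0$ be the normalized central charge at $\tau_\delta$, and put $\lambda(v)=-(v,\delta)/2$. Near $p$ we use the stability conditions $\sigma(\rho,\theta)$ with central charges
$$Z=Z_0+\zeta\lambda,\qquad\zeta=\rho e^{i\theta},\quad 0<\rho\ll1,\quad\theta\in\mathbb R .$$
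Here $\theta$ is the angle at $p$, and $\rho=\sqrt2\tanh d(p,\sigma)$. Let $\mu_E(\rho,\theta)$ be the mass computed with this $Z$. It differs from $M_E$ by a factor $1+O(\rho^2)$, so we may work with $\mu_E$.

We have $|Z_0(v)|^2=v^2+2\lambda(v)^2\in\frac12\ZZ$. Hence there are constants $c,C>0$ such that, for small $\rho$, every stable object $B$ of class other than $\pm\delta$ satisfies
\begin{equation}\label{gap}
|Z(B)|\ge c,\qquad|\lambda(B)|\le C|Z(B)|.
\end{equation}
By the description of the geometric chamber and its walls in \cite{Br} and \cite[\S2]{BB}, there is a spherical object $W$ of class $\delta$, the image of a spherical bundle under an autoequivalence, such that
$$T_W\,\sigma(\rho,\theta)=\sigma(\rho,\theta+\pi).$$
It is stable for some $\theta$, hence for all $\theta$ by \eqref{gap}, and we may assume that its phase is $\theta/\pi$. The stable objects of class $\pm\delta$ are its shifts.

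\emph{Step 2. The derivatives at $p$.} From now on $\theta$ ranges over a compact interval. By the argument for \eqref{supp}, $\mu_E$ is a locally convex function of $\zeta$. Wherever its derivatives along a ray or a circle exist, they are
\begin{equation}\label{der}
\partial_\rho\mu_E=\sum_B\lambda(B)\cos(\pi\phi_B-\theta),\qquad
\partial_\theta\mu_E=\rho\sum_B\lambda(B)\sin(\pi\phi_B-\theta),
\end{equation}
where $B$ runs over the stable factors of $E$ and $\phi_B$ is its phase. A shift of $W$ contributes $1$ to the first sum and $0$ to the second. By \eqref{gap} we get $\partial_\rho\mu_E\ge-C\mu_E$, so $\mu_E$ stays bounded as $\rho\to0$. Consequently $\partial_\rho\mu_E$ is bounded below and $\partial_\theta\mu_E=O(\rho)$.

It follows that $\mu_E$ has a limit $\mu_0$ independent of $\theta$, and that
$$f(\theta)=\lim_{\rho\to0}\frac{\mu_E(\rho,\theta)-\mu_0}{\rho}$$
exists and is continuous. The function $\rho f(\theta)$ of $\zeta$ is convex on every sector of angle less than $\pi$. Letting the angle tend to $\pi$ gives
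\begin{equation}\label{opp}
f(\theta)+f(\theta+\pi)\ge0 .
\end{equation}

\emph{Step 3. The function $\Delta(\theta)=f(\theta+\pi)-f(\theta)$ is nondecreasing.} Put $E'=T_WE$, so that $\mu_{E'}(\rho,\theta)=\mu_E(\rho,\theta-\pi)$. It suffices to show that
\begin{equation}\label{mono}
\partial_\theta(\mu_{E'}-\mu_E)\le O(\rho^2).
\end{equation}
By \eqref{gap} and the bound on the mass, the stable factors of $E$ and $E'$ other than shifts of $W$ are bounded in number, and their classes lie in a finite set. So their phases lie within $O(\rho)$ of a fixed subset $\Sigma\subset\mathbb R$, which is a finite union of cosets of $\ZZ$.

Work in the heart of objects with phases in $(\theta/\pi,\theta/\pi+1]$, in which $W[1]$ is simple. Fix $k$. Let $P$ and $P'$ be the quotients of the $k$-th cohomology objects of $E$ and $E'$ by their maximal subobjects of phase $\theta/\pi+1$. These subobjects do not contribute to the second sum in \eqref{der}. The triangle
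$$\RHom(W,E)\otimes W\to E\to E'$$
gives an inclusion $P\subset P'$, whose quotient is a sum of a bounded number of copies of $W[1]$.

Let $\psi$ be the midpoint between two consecutive points of $\Sigma$. We claim that, for small $\rho$, the Harder--Narasimhan filtrations satisfy $P_{>\psi}=P\cap P'_{>\psi}$. Suppose that
$$R=(P\cap P'_{>\psi})/P_{>\psi}\ne0 .$$
For a fixed $\epsilon>0$, the object $R\subset P/P_{>\psi}$ has phases at most $\psi-\epsilon$, while $R'=P'_{>\psi}/P_{>\psi}$ has phases at least $\psi+\epsilon$. In particular the phases of $R$ lie in an interval of length at most $1-2\epsilon$, so $|Z(R)|$ is bounded below by \eqref{gap}. But $R'/R\subset P'/P$, so $Z(R')-Z(R)=O(\rho)$. This contradicts the difference of phases and proves the claim.

Group the factors of $P$ and $P'$ into subquotients $P_\phi$ and $P'_\phi$ according to the nearest point $\phi\in\Sigma$. By the claim, $P_\phi\subset P'_\phi$ with quotient $W[1]^{\oplus n_\phi}$. Since $\lambda(W[1])=-1$, the contribution of degree $k$ to the left side of \eqref{mono} is
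$$-\rho\sum_\phi n_\phi\sin(\pi\phi-\theta)+O(\rho^2).$$
Each $\phi$ that occurs is within $O(\rho)$ of $[\theta/\pi,\theta/\pi+1]$, so its sine is at least $-O(\rho)$. This proves \eqref{mono}.

Finally, for $\theta_2\ge\theta_1+\pi$, Step 3 and \eqref{opp} give
$$2f(\theta_2)\ge\Delta(\theta_2-\pi)\ge\Delta(\theta_1)\ge-2f(\theta_1),$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Suppose that $g=T_\cA$ lies in no local group. Then a loop representing $g$ cannot be shrunk to a point of the compactified quotient. Pulling it tight gives a closed chain of geodesic segments of some length $\ell>0$, with corners only at holes. It lifts to a taut path which $g$ translates by $\ell$. Let $\sigma\in\cH$ lie on this path and let $E=\cO_S$. Proposition \ref{convex} gives
$$M_{g^kE}(\sigma)+M_{g^{-k}E}(\sigma)\ge2M_E(\sigma)\cosh(k\ell).$$

On the other hand, by \eqref{tw} and \eqref{rules}, the cone of $g^jE\to g^{j+1}E$ is a shift of $\Phi\,\Se_\cA^j\Phi^RE$. By Serre duality and \cite[Theorem 2.6]{DHKK}, both $\Se_\cA$ and its inverse have entropy zero. So $\Se_\cA^j\Phi^RE$ is a summand of an iterated extension of $e^{o(|j|)}$ shifts of a generator of $\cA$. Mass is subadditive in triangles \cite{Ik} and additive in direct sums. Hence $M_{g^{\pm k}E}(\sigma)$ grows subexponentially, a contradiction.
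\end{proof}

\section{The components}
In this section $\cA\ne0$ is admissible. Spherical twists and twists by line bundles act trivially on $H^{2,0}(S)$. So by Lemma \ref{num}, if $T_\cA$ agrees in $\Pi$ with a conjugate of a power of one of these, the two differ by an even shift.

\begin{prop}\label{hole}
Let $W$ be the image of a spherical bundle under an autoequivalence of $D(S)$, and assume that $T_\cA\cong T_W^k[2l]$ with $k,l\in\ZZ$. Then $k=1$, $l=0$, and $\cA$ is generated by an exceptional object $F$ with $i^*F\cong W$.
\end{prop}
\begin{proof}
For $n\ge0$ let $\varepsilon\colon\id\to T_W^n$ and $\varepsilon'\colon T_W^{-n}\to\id$ be the natural morphisms. The cone of $\varepsilon$ is filtered by the kernels $W^\vee\boxtimes W[1-j]$ with $0\le j<n$. Since
$$\Nat^i(\id,W^\vee\boxtimes W)=\Ext^{i-2}(W,W),$$
we have $\Nat^i(\id,T_W^n)=0$ for $i<0$ and $\Nat^0(\id,T_W^n)=\CC\varepsilon$. For $n>0$ both $\varepsilon$ and $\varepsilon'$ vanish on $W$, because $T_WW=W[-1]$. Their cones are kernels of the type considered in Lemma \ref{ks}. Note also that $\langle W\rangle$ contains no $\cO_x$, since its objects have classes in $\ZZ v(W)$.

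\emph{Step 1. We have $l=0$ and $k\ge1$.} Let $k\ge0$. As $\eta\ne0$, we have $l\ge0$. Suppose that $l\ge1$ and $(k,l)\ne(0,1)$. Then $\xi\varepsilon\in HH^{2-2l}(S)$ has negative degree, or is a scalar vanishing on $W$. So it is zero, and $\xi$ factors through the cone of $\varepsilon$. This contradicts Lemma \ref{ks}.

Let $k<0$. As $\xi\ne0$, we have $l\le1$. If $l\le0$, then $\varepsilon'\eta=0$ for the same reason. So $\eta$ factors through a shift of the cone of $\varepsilon'$, which again contradicts Lemma \ref{ks}.

Suppose that $l=1$ and $k\le0$. Then $\xi$ is a nonzero multiple of $\varepsilon'$. But $\xi=s\circ\eta'$ vanishes on $\cO_x$ when $s(x)=0$. So $\cO_x$ is a summand of the cone of $\varepsilon'$ on $\cO_x$, which lies in $\langle W\rangle$. This is impossible.

Suppose finally that $k=l=0$. Then $\eta$ is invertible, so $\Phi\Phi^R=0$ and $\Phi=0$. As $S$ is ample, the objects of $\cA$ have finite support. By Serre duality $\cA$ is then an orthogonal direct summand of $D(X)$, which is impossible since $X$ is connected.

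\emph{Step 2. A generator of $\cA$.} Composing $\Phi$ with an autoequivalence, we obtain a spherical functor $\Psi$ with twist $T_W^k$, where $W$ is now a vector bundle, say of rank $r$. Its morphism $\eta$ is a nonzero multiple of $\varepsilon$. So $\Psi\Psi^R$ is filtered by the $W^\vee\boxtimes W[-j]$, and its left adjoint $\Psi\Psi^L$ by the $W^\vee\boxtimes W[2+j]$, with $0\le j<k$. For $G\in\cA$ the object $\Psi G$ is a summand of $\Psi\Psi^R\Psi G$. It therefore lies in $\langle W\rangle$, and its cohomology sheaves are sums of copies of $W$.

Fix $x\in S$ and put $A=\Psi^L(\cO_x)[-2]$. Then $\RHom(A,G)$ is the derived fibre of $\Psi G$ at $x$, so it has cohomology in exactly the same degrees as $\Psi G$. In particular the dg algebra $\Lambda=\RHom(A,A)$ has no cohomology in positive degrees.

We claim that $A$ generates $\cA$. Let $G\in\cA$, with $\Hom^{>n}(A,G)=0$. Put $G_0=G$, and let $G_{j+1}$ be the cone of
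$$\Hom^{n-j}(A,G_j)\otimes A[j-n]\to G_j .$$
By induction $\Hom^{>n-j}(A,G_j)=0$, so $\Psi G_j$ lies in degrees at most $n-j$. The cohomology sheaves of the $G_j$ stabilize in each degree. Their homotopy colimit $G_\infty$ is therefore bounded above, has coherent cohomology, and satisfies $i^*G_\infty=0$. Hence each cohomology sheaf of $G_\infty$ has finite support.

Let $B$ be a generator of ${}^\perp\cA$. Then $\RHom(B,G_\infty)=0$, and by finiteness of supports $B^\vee\otimes G_\infty=0$. The support of $B$ is $X$. Indeed, otherwise it misses a point $y\in S$, by the choice of $S$. Then $\cO_y\in\cA$, so $\Psi(\cO_y)\in\langle W\rangle$ has a summand of nonzero isotropic class, which is impossible. By Nakayama's lemma $G_\infty=0$. So $G\to G_j$ is zero for large $j$, and $G\in\langle A\rangle$.

\emph{Step 3. Conclusion.} By Step 2, $\cA$ is the category of perfect $\Lambda$-modules. It is smooth and proper, so every module with finite-dimensional cohomology is perfect \cite{TV}. Let $G\in\cA$ correspond to the module $H^0(\Lambda)$. Then $\Psi G$ is a sum of copies of $W$, and \eqref{rules} gives $\Psi\,\Se_\cA G\cong\Psi G[1-k]$. So $\Se_\cA G$ corresponds to a module concentrated in degree $k-1$. We have $\Hom(G,\Se_\cA G)\ne0$, so the standard $t$-structure on $\Lambda$-modules forces $k=1$.

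Now $\Psi A\cong W^{\oplus r}$, and $\Lambda$ has dimension $r^2$ and is concentrated in degree $0$. The kernel of $\End(A)\to\End(W^{\oplus r})$ is a quotient of $\Hom(A,A(K_X))=\Ext^3(A,A)^*=0$. So $\Lambda$ is a matrix algebra, and $A\cong F^{\oplus r}$ with $F$ exceptional and $\Psi F\cong W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By Proposition \ref{local}, $T_\cA$ lies in a local group. By Lemma \ref{num} it acts on $\HH$ as the identity or as the half-turn about some $\tau_\delta$. So in $\Pi$ it is a power, possibly trivial, of the spherical twist of a hole. Apply Proposition \ref{hole}.
\end{proof}

We also need to treat the cusp $\infty$.

\begin{lemm}\label{cusp}
If $T_\cA\cong u\circ(\otimes\,\cO_S(kh)[2l])\circ u^{-1}$ with $k<0$, then $\cA$ contains a skyscraper sheaf, and $\rk\cA\ge3$.
\end{lemm}
\begin{proof}
Since $\eta\ne0$ we have $l\ge1$, and since $\xi\ne0$ we have $l\le1$. So $\xi$ is conjugate to a nonzero section of $\cO_S(-kh)$, and it is invertible on $E=u(\cO_y)$ for general $y\in S$. There it factors as
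$$T_\cA E\stackrel{\eta'}{\longrightarrow}E(-\iota h)[2]\stackrel{s}{\longrightarrow}E[2].$$
The middle object is indecomposable, so both maps are invertible. The second shows that $E$ has finite support. The first shows that $i^*\pi'i_*E=0$, so the support of $\pi'i_*E$ misses $S$. Hence
$$\End(\pi'i_*E)=\Hom(i_*E,\pi'i_*E)=0,$$
and $i_*E\in\cA$. As $\cA$ is thick, it contains a skyscraper sheaf. The class of this sheaf lies in the kernel of $i^*$ on $K(\cA)$, while $1-T_\cA$ has rank $2$ on $N$. Lemma \ref{num} gives $\rk\cA\ge3$.
\end{proof}

\section{The decompositions}
We first prove two lemmas. The first is a version for free products of Artin's theorem on braids \cite{Ar}.

\begin{lemm}\label{hurwitz}
Let $H=\langle b_1\rangle*\dots*\langle b_n\rangle$ be a free product of $n\le3$ nontrivial cyclic groups. Let $x_1,\dots,x_n$ be conjugates of the $b_j$, taken in some order, with $x_1\cdots x_n=b_1\cdots b_n$. Then Hurwitz moves transform $(x_j)$ into $(b_j)$.
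\end{lemm}
\begin{proof}
Consider the tree whose vertices are the elements $w\in H$ and the cosets $w\langle b_j\rangle$, with $w$ joined to $w\langle b_j\rangle$. The group $H$ acts freely on its edges. Let $o$ be the vertex $1$, let $v_j$ be the vertex fixed by $x_j$, and put $v_0=v_{n+1}=o$.

Using Hurwitz moves, make $\sum d(o,v_j)$ minimal. Suppose that $n=3$ and that $v_2$ lies on both $[o,v_1]$ and $[o,v_3]$. Then replace $(x_2,x_3)$ by $(x_2x_3x_2^{-1},x_2)$. The sum does not increase, so it is unchanged, and the second vertex is now farther from $o$ than the third. We may thus assume that, for each $j$, at least one of $v_{j-1}$, $v_{j+1}$ lies in the same branch at $v_j$ as $o$.

We claim that $v_{j-1}$ and $x_jv_{j+1}$ lie in different branches at $v_j$. Suppose not, and suppose that $v_{j-1}$ lies in the branch of $o$. Then so does $x_jv_{j+1}$, while $v_{j+1}$ does not, as $x_j$ fixes no branch. Hence $d(o,x_jv_{j+1})<d(o,v_{j+1})$, against minimality. If instead $v_{j+1}$ lies in the branch of $o$, argue in the same way with $x_j^{-1}v_{j-1}$.

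By the claim, the path through $o,\ v_1,\ x_1v_2,\ \dots,\ x_1\cdots x_no$ is a geodesic. The only cosets on the geodesic from $o$ to $b_1\cdots b_no$ are the $b_1\cdots b_{j-1}\langle b_j\rangle$. So $v_1=\langle b_1\rangle$ and $x_1=b_1$, and then successively $x_j=b_j$ for all $j$.
\end{proof}

The argument for local freeness in the second lemma goes back to \cite{Po}.

\begin{lemm}\label{unique}
Let $E$ be a line bundle on $X$, or the Mukai bundle in genus $6,\dots,10$. If $F\in D(X)$ is exceptional and $i^*F\cong i^*E$, then $F\cong E$.
\end{lemm}
\begin{proof}
Write $K=K_X$. We first note that
\begin{equation}\label{van}
H^i(S,E^*\otimes E(jK))=0\qquad\text{for }i\le1,\ j\ge1 .
\end{equation}
For $i=0$ this holds because $i^*E$ is simple, and for line bundles it is clear. In the remaining cases $S$ is a complete intersection in $G(2,5)$, $OG_+(5,10)$, $G(2,6)$, $LG(3,6)$ or $G_2$, and $i^*E$ is the restriction of the tautological bundle $U$ \cite{M2}. By Bott's theorem no twist of $U^*\otimes U$ has intermediate cohomology on these varieties, so the Koszul complex gives \eqref{van}.

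By \eqref{van}, the maps $\Ext^i(F,F((j+1)K))\to\Ext^i(F,F(jK))$ are injective for $i\le2$ and $j\ge1$. For $j=1$ the target is zero by Serre duality. So all these groups vanish, and dually $\Ext^i(F,F(-jK))=0$ for $i\ge1$ and $j\ge0$. Taking $j$ large, we see that the local Ext sheaves of $F$ vanish in positive degrees. Hence a minimal free complex for $F$ at any point has only one term, and $F$ is a vector bundle.

Now $H^1(X,E^*\otimes F(jK))$ vanishes for large $j$, and by \eqref{van} for all $j\ge1$. So the isomorphism on $S$ extends to a map $E\to F$. Its determinant has no zero on the ample divisor $S$, hence none on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D(X)=\langle\cA_1,\dots,\cA_n\rangle$ with $n\ge2$ and all $\cA_j$ nonzero and tame. Let $x_j\in\Pi$ be the class of $T_{\cA_j}$. We have
$$x_1\cdots x_n=t^{\iota},\qquad\sum\rk\cA_j=4 .$$
By Theorem \ref{small}, each component is generated by an exceptional object or has rank at least $2$. By Propositions \ref{local} and \ref{hole}, each $x_j$ is a nontrivial element of the local group of a special point; we say that $\cA_j$ lies at this point. A component at an ordinary hole is exceptional.

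A component at $\infty$ has $x_j$ conjugate to $t^{-k}$ for some $k\ne0$. Suppose that $k<0$. By Lemma \ref{cusp} it has rank at least $3$ and contains a skyscraper sheaf. Any other component is then generated by an exceptional object of rank zero. This is impossible, because the restriction of an exceptional object to $S$ has a root as its class. So $k>0$.

Put $d=\iota+\sum k$, summed over the components at $\infty$. In the abelianization of \eqref{free}, the components at each other special point have total exponent $d$. The spherical twists at a given hole are all conjugate, so exactly $d$ components lie at each ordinary hole.

Suppose that some component lies at $\infty$. Counting ranks gives $de_0\le2$. Hence $d=2$, $e_0=1$, and no component lies at $q$. The order of the local group of $q$ then divides $2$, contrary to the table. So no component lies at $\infty$, and exactly $\iota e_0$ components lie at ordinary holes.

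For $\PP^3$, $Q^3$, $V_5$ and $X_{22}$ we have $\iota e_0\ge3$, so all components are exceptional. The theorem then follows from the transitivity on full exceptional collections proved in \cite{NV}.

In the other cases $\iota e_0\le2$. The remaining components lie at $q$ and have total rank $2$ or $3$. An exceptional component can lie at $q$ only if $m=3$. As genus $4$ is excluded, $X$ is then a cubic threefold. There would be two such components, of total exponent $\pm6$, whereas $d=2$. So in every case exactly one component lies at $q$, and its exponent is $\iota$.

If $\iota=1$, we can apply Lemma \ref{hurwitz} to \eqref{free}. If $\iota=2$, write $\Pi=\langle a\rangle*\langle b\rangle$ and $t=ab$, with $b$ at $q$. The $x_j$ lie in the subgroup of index two
$$H=\langle a\rangle*\langle bab^{-1}\rangle*\langle b^2\rangle,\qquad t^2=a\cdot bab^{-1}\cdot b^2 .$$
Each $x_j$ is conjugate in $H$ to one of these three generators. The abelianization of $H$ shows that each generator occurs once, so Lemma \ref{hurwitz} applies to $H$.

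All of this holds for the standard decomposition as well. So after mutations the $x_j$ are the classes of the twists of the standard components. Let $E$ be one of the standard exceptional bundles, in position $j$. By Proposition \ref{hole}, $\cA_j$ is generated by an exceptional object $F$ with $i^*F\cong i^*E$, and $F\cong E$ by Lemma \ref{unique}. The one remaining component is the orthogonal of the others, so it is $\cK_X$.
\end{proof}

\section{The bundles}
In this section $X$ has genus $10$. Let $\langle\cA_1,\cA_2,\cA_3\rangle$ be a mutation of the standard decomposition. Write $\cA_j=\Theta_j(D(Y_j))$, where $Y_j$ is a point or $C_X$, and put $d_j=\dim Y_j$. Thus $d_1+d_2+d_3=1$. The next proof adapts Bondal's argument for exceptional collections \cite{Bo}.

\begin{prop}\label{bundles}
Up to shifts, the kernels of the $\Theta_j$ are vector bundles.
\end{prop}
\begin{proof}
This holds for Kuznetsov's decomposition \cite[6.4]{K1}. It is preserved by the rotation to $\langle\cA_2,\cA_3,\cA_1(h)\rangle$ and by its inverse. Every elementary mutation is a composite of rotations and of the right mutation of the first component through the second. So it suffices to treat this one.

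Let $E=\Theta_1(\cO_y)$, and let $R$ be its right mutation through $\cA_2$. There is a triangle $R\to E\to\Theta_2(M)$. The object $M$ lies in degrees at most $0$, because there are no negative Ext groups between bundles. So the derived fibres of $R$ lie in degrees at most $1+d_2$.

The right mutation of $R$ through $\cA_3$ is $\Se_{D(X)}^{-1}\Se_{\cA_1}E=E(h)[d_1-3]$. So there is also a triangle
$$\Theta_3(M')\to E(h)\to R[3-d_1].$$
For the same reason as before, $M'$ lies in degrees at least $-d_3$. Hence the derived fibres of $R$ lie in degrees at least $2-d_1-d_3=1+d_2$. Thus $R[1+d_2]$ is a vector bundle for every $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ten}]
By Theorem \ref{main} the image of $\Theta$ is a mutation of $\cK_X$. So $D(C)\cong D(C_X)$ and $C\cong C_X$. Autoequivalences of $D(C_X)$ send points to shifted points. By Proposition \ref{bundles} we may therefore assume that the $E_y=\Theta(\cO_y)$ are vector bundles.

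Since $\Theta$ is fully faithful, $\Ext^*(E_y,E_y)=\CC\oplus\CC[-1]$. So $i^*E_y$ is simple, with isotropic Mukai vector. Mutation through a component $\cB$ acts on the restrictions by $T_\cB^{\pm1}$. Hence this vector is the image of $(3,h,3)$ under an isometry of $N$, and it is primitive. On a K3 surface of Picard number one, a simple bundle with primitive isotropic Mukai vector is Gieseker stable \cite[Proposition 3.14]{M1}. Restricting saturated subsheaves to $S$ shows that $E_y$ is Gieseker stable on $X$.

The moduli space is smooth of dimension one at each $E_y$. The map $y\mapsto E_y$ is injective, and it is bijective on tangent spaces. So it identifies $C$ with a connected component.

For the last assertion start from the mutation $\langle\Theta(D(C_X)),\cO,U^*\rangle$ of the standard decomposition. As $h^0(U^*)=7$, mutations of the last two components give pairs of bundles $(V,V')$ whose ranks are consecutive terms of the sequence $1,2,13,89,\dots$, defined by $r_{n+1}=7r_n-r_{n-1}$. Mutating the curve through $V$ gives bundles of rank
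$$\chi(E_y,V)\rk V-\rk E_y .$$
This number is positive, so it is at least $\rk V-\rk E_y$, which is unbounded.
\end{proof}

\end{document}
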